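\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bt}{\mathbf{t}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Smooth classification and chaotic renormalization\\ for circle homeomorphisms with two breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify, up to smooth conjugacy, the circle homeomorphisms with two breaks of the same sign and bounded combinatorics of high type. The mean nonlinearity is non-zero, and the two sizes are arbitrary but distinct. Renormalization attaches to each map a sequence in three symbols. The conjugacy between two maps is $C^{1+\gamma}$ if their sequences eventually agree, and it is singular otherwise. All allowed sequences occur in an explicit two-parameter family. In particular, renormalization can act as a full shift inside one topological class, and then no Borel system of numerical invariants classifies the maps of that class.
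\end{abstract}

\section{Introduction and results}

A sufficiently smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation (Herman \cite{H}, Yoccoz \cite{Y}, Sinai and Khanin \cite{SK}). The same phenomenon, called rigidity, holds for homeomorphisms with one \emph{break}, that is, one jump of the derivative. Their renormalizations approach a family of Moebius maps (Khanin and Vul \cite{KV}), on which renormalization is hyperbolic (Khanin and Teplinsky \cite{KT}). For almost every rotation number, including those of bounded type, the rotation number and the size of the break determine the map up to $C^1$ conjugacy \cite{KK,KKM}.

For several breaks and bounded combinatorics, Cunha and Smania \cite{CS1} proved that the renormalizations again approach piecewise Moebius maps. When the mean nonlinearity vanishes the limit maps are piecewise affine, and rigidity holds \cite{CS2}; Berk and Trujillo \cite{BT} extended this to almost every combinatorics. For non-zero mean nonlinearity one has to understand the dynamics on the Moebius family. Ghazouani and Khanin \cite{GK} related it to the action of a mapping class group on a character variety. Goncharuk, Gorbovickis and Yampolsky \cite{GGY1,GGY2} recently proved hyperbolicity for bounded combinatorics and small breaks.

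In this paper we solve the smooth classification problem for two breaks of the same sign, without any smallness assumption, when the combinatorics is bounded and of high type. Some topological classes are rigid. Each of the others contains a continuum of smooth classes, and these cannot be parametrized by moduli. For comparison, rigidity is known to fail for Lorenz maps \cite{MW} and for circle maps with a flat piece \cite{MP}; in \cite{MP} the smooth classes form a foliation of finite codimension. See \cite{MPW} for a general discussion of what should replace rigidity.

\subsection{Renormalization: itineraries}

Fix $c_1>c_2>0$ and put $c=c_1+c_2$. Negative sizes reduce to this case by the change of coordinate $x\mapsto -x$.

\begin{definition}
Let $\mathcal B$ be the set of orientation-preserving homeomorphisms $f$ of $\R/\Z$, with two marked points $x_1\ne x_2$, such that
\begin{itemize}
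\item[(i)] for some $\nu\in(0,1]$, $f$ is a $C^{2+\nu}$ diffeomorphism on each of the two closed arcs bounded by $x_1$ and $x_2$;
\item[(ii)] $\log Df(x_i^+)-\log Df(x_i^-)=c_i$ for $i=1,2$.
\end{itemize}
\end{definition}

The mean nonlinearity $\int D^2f/Df$ of such a map is $-c$. Suppose that the rotation number $\rho$ is irrational. Let $\mu$ be the invariant probability and put $\beta=\mu([x_1,x_2])$. By Denjoy's theorem, two maps with the same pair $(\rho,\beta)$ are conjugate by a unique orientation-preserving homeomorphism $h$ respecting the marked points. Any $C^1$ conjugacy between them must equal $h$.

An \emph{itinerary} is a sequence $\omega=(N_k,M_k)_{k\ge0}$ of pairs of integers $N_k,M_k\ge3$. We write
$$n_k=N_k+M_k,\qquad r_k=\frac{M_k-N_k}{M_k+N_k}.$$
The relations
\begin{equation}\label{comb}
\rho_k=\frac1{n_k-\rho_{k+1}},\qquad 1-\beta_k=\rho_k(M_k-\beta_{k+1})
\end{equation}
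are contracting backwards, so they have a unique solution in $[0,1]^2$. It satisfies
\begin{equation}\label{comb2}
\beta_k=\rho_k(N_k+\beta_{k+1}-\rho_{k+1}),\qquad \rho_k<\beta_k<1-\rho_k,
\end{equation}
and $\rho_0$ has partial quotients $n_0-1,1,n_1-2,1,n_2-2,\dots$. The \emph{topological class} $\T(\omega)$ is the set of $f\in\mathcal B$ with $(\rho,\beta)=(\rho_0,\beta_0)$.

Lift $f\in\T(\omega)$ to $\R$, with rotation number $\rho_0$ and $x_1<x_2<x_1+1$. Define
$$F_{-1}(x)=x+1,\qquad F_0=f,\qquad F_{k+1}=F_{k-1}^{-1}\circ F_k^{n_k},$$
$$y_0=x_1,\quad z_0=x_2,\qquad y_{k+1}=F_k^{1-n_k}F_{k-1}(y_k),\quad z_{k+1}=F_k^{1-N_k}(z_k),$$
$$I_k^A=[y_k,z_k],\qquad I_k^B=[z_k,F_{k-1}(y_k)],\qquad J_k=I_k^A\cup I_k^B.$$
The $k$-th \emph{renormalization} $R^kf$ is the circle map induced by $F_k$ on $\R/F_{k-1}$. We represent it by the three branches $F_k|I_k^A$, $F_k|I_k^B$ and $F_{k-1}|J_k$, in the affine coordinate in which $J_k=[0,1]$. We write $d_{C^2}(R^kf,R^kg)$ for the sum of the $C^2$ distances between corresponding branches, once their domains are affinely identified, plus the distance between the points $z_k$.

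Our normal forms are the following. For $a,b>0$ and $c'\in\R$, let $h_{a,b,c'}$ be the homeomorphism of $\R$ which commutes with $t\mapsto t+1$ and is given on $[0,1]$ by $e^{bh(t)}=H(e^{at})$. Here $H$ is the unique increasing Moebius map from $[1,e^a]$ onto $[1,e^b]$ for which $Dh(0^+)=e^{c'}Dh(1^-)$. For $m=(a,b)$ and $\theta=(\theta_1,\theta_2)$, set
\begin{equation}\label{family}
h_1=h_{b,a,c_1},\qquad h_2=h_{a,b,c_2},\qquad f_{m,\theta}(t)=h_1\big(h_2(t-\theta_1)-\theta_2\big).
\end{equation}
This map is piecewise Moebius in the coordinate $e^{at}$. Put $m_*=(c_1/2,c_1/2)$.

\subsection{Main results}

Let $r_*=c_2/c_1$ and fix $\ve>0$. An itinerary is \emph{admissible} if it is bounded and
$$n_k\ge L,\qquad |r_k|\le1-\ve,\qquad \big||r_k|-r_*\big|\ge\ve\qquad\text{for all }k.$$
Here $L=L(c_1,c_2,\ve)$ is a large constant, and the assertion of the theorems is that they hold for a suitable $L$. The upper bound on $n_k$ is arbitrary. The set of \emph{symbols} allowed at level $k$ is
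$$S_k=\begin{cases}\{-,0,+\}&\text{if }|r_k|<r_*,\\ \{-\}&\text{if }r_k>r_*,\\ \{+\}&\text{if }r_k<-r_*.\end{cases}$$

\begin{maintheorem}\label{T1}
Let $\omega$ be admissible. There is a continuous injection $s\mapsto\theta(s)$ of $\prod_kS_k$ into $\R^2$ such that $f_s:=f_{m_*,\theta(s)}$ belongs to $\T(\omega)$ and the following holds. For every $f\in\T(\omega)$ there is a sequence $s=s(f)$, unique up to changing finitely many terms, such that
$$d_{C^2}(R^kf,R^kf_s)\le C\la^k\qquad\text{for some }C>0,\ \la<1.$$
\end{maintheorem}

The tail of $s(f)$ is a complete invariant.

\begin{maintheorem}\label{T2}
Let $\omega$ be admissible, and let $h$ be the conjugacy between $f,g\in\T(\omega)$. The following are equivalent.
\begin{itemize}
\item[(i)] $s_k(f)=s_k(g)$ for all large $k$.
\item[(ii)] $h$ is a $C^{1+\gamma}$ diffeomorphism for some $\gamma>0$.
\item[(iii)] $h$ has a finite non-zero derivative at some point.
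\end{itemize}
If they fail, $h$ is singular. Every $f\in\T(\omega)$ is $C^{1+\gamma}$ conjugate to one of the maps $f_s$.
\end{maintheorem}

\begin{maintheorem}\label{T3}
Let $\omega$ be admissible.
\begin{itemize}
\item[(a)] If $|r_k|>r_*$ for all large $k$, then any two maps in $\T(\omega)$ are smoothly conjugate.
\item[(b)] Otherwise the parameters $\theta(s)$ form a Cantor set. Let $\Psi$ be a Borel map from this set to a Polish space which is constant on $C^1$ conjugacy classes. Then $\Psi$ takes the same value on uncountably many maps whose mutual conjugacies are singular.
\item[(c)] Suppose that $\omega$ is constant and $|r_0|<r_*$. Then $\T(\omega)$ contains a Cantor set of maps $f_{m,\theta}$, considered up to projective isomorphism, on which renormalization acts as the two-sided full shift on three symbols.
\end{itemize}
\end{maintheorem}

Part (a) gives rigidity for arbitrarily large breaks. Parts (b) and (c) apply to all sizes, however small; for instance, take $N_k=M_k=N$ with $N$ large. This does not conflict with the perturbative results, where the breaks are small in relation to a fixed bound on the combinatorics. We do not treat more than two breaks, equal sizes, or itineraries which are not admissible.

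Here is an informal picture of the symbols. The graph of $F_k$ is concave between its corners, and it almost touches the diagonal at the larger break. The smaller break can lie far from the diagonal, or just after the larger one, or just before it. When $|r_k|<r_*$, all three positions produce the same passage times $N_k$ and $M_k$.

The proof uses traces as coordinates, following the point of view of \cite{GK}. They satisfy an explicit second-order recurrence, which we solve near an anti-integrable limit in the sense of Aubry and Abramovici \cite{AA}. The passage from smooth maps to Moebius maps relies on \cite{CS1}.

The paper is organized as follows. Section \ref{s2} introduces the Moebius models and computes their traces. Section \ref{s3} codes the solutions of the recurrence by symbols. In Section \ref{s4} we show that every map in $\T(\omega)$ follows one of these solutions, and we prove Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{s5}.

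\section{Piecewise Moebius models and their traces}\label{s2}

A \emph{projective circle} is an oriented circle with an atlas whose changes of charts lie in $PSL(2,\R)$. Lifting the developing map continuously to $\R^2\setminus\{0\}$ selects a lift of the holonomy to $SL(2,\R)$. Its trace is called the trace of the circle. The \emph{Hopf circle} with multiplier $a>0$ is $(0,\infty)/(\xi\sim e^a\xi)$. It has trace $2\cosh(a/2)$ and a \emph{Hopf coordinate} $t=a^{-1}\log\xi\in\R/\Z$, defined up to rotation.

If a projective circle has trace greater than $2$, its holonomy acts on the universal cover of $\R P^1$ with an integer translation number. The circle is a Hopf circle exactly when this integer is zero, for then the developing image is an interval between consecutive fixed points. So the property of being a Hopf circle is preserved by deformations along which the trace stays greater than $2$.

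Let $m=(a,b)\in(0,\infty)^2$ and $T=(T_1,T_2)$ with $T_1,T_2>1$. Glue the intervals $t\in[0,T_1+1]$ and $u\in[0,T_2+1]$ by the identifications
$$t=T_1+\xi\ \sim\ u=h_2(\xi),\qquad u=T_2+\xi\ \sim\ t=h_1(\xi)\qquad(0\le\xi\le1).$$
The charts $e^{at}$ and $e^{bu}$ make the result a projective circle $C(m,T)$. The \emph{model} $\M(m,T)$ is the homeomorphism of $C(m,T)$ given by $t\mapsto t+1$ for $0\le t\le T_1$ and by $u\mapsto u+1$ for $0\le u\le T_2$. It is projective except for a break of size $c_1$ at $x_1=\{t=0\}$ and a break of size $c_2$ at $x_2=\{u=0\}$. The traces of its two branches are
$$\bt(m)=\big(2\cosh(a/2),\,2\cosh(b/2)\big).$$

We will use throughout the notation
$$\sigma=a+b,\quad \delta=a-b,\quad \Delta=\sinh\tfrac a2\,\sinh\tfrac b2,\quad U=\tfrac12(aT_1+bT_2),\quad W=\tfrac12(aT_1-bT_2),$$
$$S(x)=\sinh(x/4),\qquad P(x)=S(x-c_1)\,S(x-c_2).$$
For every $T\in\R^2$, define $\tau=\tau_m(T)$ by
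\begin{equation}\label{tau}
\Delta\,\tau=P(\sigma)e^{U}+P(-\sigma)e^{-U}-P(\delta)e^{W}-P(-\delta)e^{-W},
\end{equation}
and put $\tau^\sharp_m(T)=\tau_m(T_1-1,T_2+1)$.

We represent the point $e^\zeta$ by the vector $v(\zeta)=(e^{\zeta/2},e^{-\zeta/2})$, and we set $D_a=\operatorname{diag}(e^{a/2},e^{-a/2})$. Let $H_i\in SL(2,\R)$ be the matrix of the Moebius map which defines $h_i$, with the sign for which $H_iv(0)$ is a positive multiple of $v(0)$.

\begin{pro}\label{trace}
For all $T\in\R^2$ we have $\tr\big(H_1D_b^{-T_2}H_2D_a^{-T_1}\big)=\tau_m(T)$. In particular, $C(m,T)$ has trace $\tau_m(T)$.
\end{pro}

\begin{proof}
The matrix
$$K(a,b,c')=\frac1{\sqrt\Delta}\begin{pmatrix}S(a+b+c')&S(a-b-c')\\ S(a-b+c')&S(a+b-c')\end{pmatrix}$$
has determinant $1$, and
$$K(a,b,c')\,v(\pm a/2)=e^{\pm c'/4}\Big(\frac{\sinh(a/2)}{\sinh(b/2)}\Big)^{1/2}v(\pm b/2).$$
If a matrix of determinant $1$ sends $v(\zeta)$ to $\ell\, v(\zeta')$, then $d\zeta'/d\zeta=\ell^{-2}$. Hence
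$$H_2=D_b^{1/2}K(a,b,c_2)D_a^{-1/2},\qquad H_1=D_a^{1/2}K(b,a,c_1)D_b^{-1/2}.$$
The half powers cancel in the trace, and its four terms are those of \eqref{tau}. The product in the statement is the change of charts along one turn of $C(m,T)$.
\end{proof}

Passing from $\tau$ to $\tau^\sharp$ replaces $(U,W)$ by $(U-\delta/2,\,W-\sigma/2)$. Therefore
\begin{align}
\Delta(\tau^\sharp-e^{-\delta/2}\tau)&=p_+P(\delta)e^W-p_-P(-\delta)e^{-W}+2\sinh(\delta/2)P(-\sigma)e^{-U},\label{E}\\
\Delta(\tau^\sharp-e^{\delta/2}\tau)&=p'_+P(\delta)e^W-p'_-P(-\delta)e^{-W}-2\sinh(\delta/2)P(\sigma)e^{U},\label{Ep}
\end{align}
where
$$p_+=e^{-\delta/2}-e^{-\sigma/2},\quad p_-=e^{\sigma/2}-e^{-\delta/2},\quad p'_+=e^{\delta/2}-e^{-\sigma/2},\quad p'_-=e^{\sigma/2}-e^{\delta/2}.$$
These four coefficients are positive, because $|\delta|<\sigma$.

The next two lemmas describe renormalization of the models and its inverse. Let $\Theta_0=(0,1)\times(-1,0)$. For $\theta\in\Theta_0$, the breaks of $f_{m,\theta}$ are
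$$x_2'=\theta_1,\qquad x_1'=f_{m,\theta}^{-1}(0)\in(\theta_1-1,\theta_1).$$

\begin{lemma}\label{forward}
Let $N,M\ge3$ be integers, $\theta\in\Theta_0$, and let $F$ be the lift of $\M(m,(N,M)+\theta)$. Let $G$ be the generator of the deck group. In the coordinate $t$, the map induced by $G^{-1}F^{N+M}$ on $\R/F$ is $f_{m,\theta}$. Its branches on $[x_1',x_2']$ and $[x_2',x_1'+1]$ have traces $\tau^\sharp_m(\theta)$ and $\tau_m(\theta)$ respectively.
\end{lemma}

\begin{proof}
Extend the coordinates $t$ and $u$ along orbits, so that $F$ adds $1$ to each of them. Then $G^{-1}F^{N+M}$ sends $t$ to $h_1(h_2(t+N+M-T_1)-T_2)=f_{m,\theta}(t)$.

On $[x_2',x_1'+1]$ the arguments of $h_2$ and $h_1$ in \eqref{family} both lie in $[0,1]$. So the branch is $H_1D_b^{-\theta_2}H_2D_a^{-\theta_1}$. On $[x_1',x_2']$ the same is true after replacing $\theta$ by $(\theta_1-1,\theta_2+1)$, which does not change the map. Now apply Proposition \ref{trace}.
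\end{proof}

\begin{lemma}\label{backward}
Let $T_1>2$ and $T_2>1$. Suppose that $C(m',T)$ and $C(m',(T_1-1,T_2+1))$ are Hopf circles with multipliers $a$ and $b$, and put $m=(a,b)$. Then in a Hopf coordinate $\M(m',T)=f_{m,\theta}$, with $\theta\in\Theta_0$ and $x_1'<0$. The parameter $\theta$ depends continuously on $(m',T)$.
\end{lemma}

\begin{proof}
Let $F=\M(m',T)$ and $C=C(m',T)$. Define a second projective structure $C^\sharp$ on the same circle: keep the charts away from $x_2$, and near $x_2$ use the charts of $C$ composed with $F$. This moves the gluing by $h_2$ one iterate backwards, so $C^\sharp$ is isomorphic to $C(m',(T_1-1,T_2+1))$.

The identity $C\to C^\sharp$ is projective except for a break of size $c_2$ at $x_2$. The map $F\colon C^\sharp\to C$ is projective except for a break of size $c_1$ at $x_1$. Choose Hopf coordinates $t$ on $C$ and $u$ on $C^\sharp$ with $t(Fx_1)=0$ and $u(x_2)=0$. Put $\theta_1=t(x_2)\in(0,1)$ and $\theta_2=u(x_1)\in(-1,0)$. By the uniqueness in the definition of $h_{a,b,c'}$,
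$$u=h_{a,b,c_2}(t-\theta_1),\qquad t\circ F=h_{b,a,c_1}(u-\theta_2).$$
Thus $F=f_{m,\theta}$, and $x_1'<0$ because $x_1<Fx_1<x_2$. The Hopf coordinates are determined by the developing maps and the fixed points of the holonomies, so they vary continuously.
\end{proof}

\section{Symbolic representation}\label{s3}

Let $\Theta=[-1,2]\times[-2,1]$, and write $T_k=(N_k,M_k)+\theta_k$. In this section we study sequences $(m_k,\theta_k)$ with $\theta_k\in\Theta$ which satisfy
\begin{align}
(\tau_{m_k},\tau^\sharp_{m_k})(T_k)&=\bt(m_{k-1})+e_k,\label{Rm}\\
(\tau^\sharp_{m_k},\tau_{m_k})(\theta_k)&=\bt(m_{k+1})+e'_k,\label{Rp}
\end{align}
with errors $|e_k|,|e'_k|\le1$. For $s\in S_k$ define the \emph{box}
$$Q_k^s=\{m:\ |\sigma-c_1|\le\kappa,\ |\delta-\delta_k^s|\le\kappa\},\qquad \delta_k^\pm=\pm c_2,\quad \delta_k^0=r_kc_1.$$
We take $\kappa=\kappa(c_1,c_2,\ve)>0$ so small that the following properties hold, together with Lemma \ref{theta} below.
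\begin{itemize}
\item The boxes of a given level are disjoint, and $a,b\ge\kappa$ on all of them.
\item $P'$ does not vanish on $[c_i-\kappa,c_i+\kappa]$, for $i=1,2$.
\item $\pm(\delta-r_k\sigma)\ge\kappa$ on $Q_k^\pm$, and $|\delta|\le c_2-\kappa$ on $Q_k^0$.
\end{itemize}

Fix a compact set $\mathcal R\subset(0,\infty)^2$ which contains $m_*$ and all the boxes. In this section the constants, and the lower bound required of $L$, depend only on $c_1,c_2,\ve$ and $\mathcal R$. We omit the index $k$ when a single level is involved. Since $N,M\ge\ve n/2$, there is $\chi>0$ such that for $m\in\mathcal R$, $\theta\in\Theta$ and $T=(N,M)+\theta$,
\begin{equation}\label{UW}
U-|W|=\min(aT_1,bT_2)\ge\chi n,\qquad W=\frac n4(\delta-r\sigma)+\frac{a\theta_1-b\theta_2}2 .
\end{equation}

\begin{pro}\label{coding}
Let $(m_k,\theta_k)$ satisfy \eqref{Rm} and \eqref{Rp}, with $m_k\in\mathcal R$.
\begin{itemize}
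\item[(A)] If $e_k\to0$ and $\liminf\sigma_k\ge c_1$, then for every large $k$ there is $s_k\in S_k$ with $m_k\in Q_k^{s_k}$.
\item[(B)] Let $(\tilde m_k,\tilde\theta_k)$ be another such sequence. Put $d_k=|m_k-\tilde m_k|$, and let $\epsilon_k$ bound the errors of both sequences at level $k$. If $m_k$ and $\tilde m_k$ lie in the same box, then
\begin{equation}\label{contr}
d_k\le\tfrac1{10}(d_{k-1}+d_{k+1})+C\epsilon_k,\qquad |\theta_k-\tilde\theta_k|\le C(d_k+d_{k+1}+\epsilon_k).
\end{equation}
\end{itemize}
\end{pro}

We first prove two lemmas.

\begin{lemma}\label{theta}
If $\kappa$ is small, then for $m,\tilde m$ in the same box and $\theta,\tilde\theta\in\Theta$,
$$|\theta-\tilde\theta|\le C\Big(|m-\tilde m|+\big|(\tau_m,\tau_m^\sharp)(\theta)-(\tau_{\tilde m},\tau_{\tilde m}^\sharp)(\tilde\theta)\big|\Big).$$
\end{lemma}

\begin{proof}
Suppose first that $\sigma=c_1$ and $|\delta|\le c_2$. Then $P(\sigma)=0$ and $P(-\sigma)>0$. The numbers $P(\pm\delta)$ are non-negative and not both zero. Use $(U,W)$ as linear coordinates on the $\theta$-plane. By \eqref{Ep}, $\tau^\sharp-e^{\delta/2}\tau$ is a function of $W$ alone, with positive derivative. By \eqref{tau}, $\partial\tau/\partial U<0$. So $\theta\mapsto(\tau,\tau^\sharp)$ is an injective local diffeomorphism. By compactness it is bi-Lipschitz on $\Theta$, uniformly along this segment of values of $m$. The bound survives perturbations with a small Lipschitz constant, so it holds on the boxes when $\kappa$ is small. Finally, the map is Lipschitz in $m$.
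\end{proof}

\begin{lemma}\label{Phi}
Let $s\in S_k$ and $\theta\in\Theta$, and let $t\in\R^2$ be at distance at most $1$ from the convex hull of $\bt(\mathcal R)$. The equation
$$(\tau_m,\tau^\sharp_m)\big((N_k,M_k)+\theta\big)=t$$
has exactly one solution $m=\Phi_k^s(t,\theta)$ in $Q_k^s$. The map $\Phi_k^s$ is $C/n_k$-Lipschitz.
\end{lemma}

\begin{proof}
The equation is equivalent to the pair \eqref{tau}, \eqref{E}, with $(\tau,\tau^\sharp)$ replaced by $t$. Multiply \eqref{tau} by $e^{-U}$. By \eqref{UW}, it then says that $P(\sigma)$ equals a function of $(m,\theta,t)$ whose $C^1$ norm is $O(ne^{-\chi n})$. Inverting $P$ near $c_1$, we get $\sigma=c_1+\Xi_1$, where $\Xi_1$ obeys the same bound.

If $s=+$, then $W\ge\kappa n/4-C$ on the box. Multiplying \eqref{E} by $e^{-W}$ and inverting $P$ near $c_2$ gives $\delta=c_2+\Xi_2$, with $\Xi_2$ exponentially small in $C^1$. The case $s=-$ is the same, with $P(-\delta)$ in place of $P(\delta)$.

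If $s=0$, both $P(\delta)$ and $P(-\delta)$ are positive and bounded away from zero. Then \eqref{E} is a quadratic equation for $e^W$ with exactly one positive root. So it says that $W$ equals a function of $(m,\theta,t)$ with bounded $C^1$ norm. By \eqref{UW} and the equation for $\sigma$, this becomes $\delta=rc_1+\Xi_2$ with $\|\Xi_2\|_{C^1}\le C/n$.

In all cases the system has the form $(\sigma,\delta)=(c_1,\delta^s)+\Xi(m,\theta,t)$ with $\|\Xi\|_{C^1}\le C/n$. The contraction principle applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coding}]
For (B), Lemma \ref{theta} and \eqref{Rp} give the second inequality. By Lemma \ref{Phi} and \eqref{Rm},
$$d_k\le\frac CL\big(d_{k-1}+\epsilon_k+|\theta_k-\tilde\theta_k|\big).$$
The first inequality follows when $L$ is large.

For (A), let $k$ be large. The numbers $\tau(T_k)$ and $\tau^\sharp(T_k)$ are bounded, so \eqref{tau} and \eqref{UW} give $P(\sigma)=O(e^{-\chi n})$. The hypothesis on $\sigma_k$ excludes the root $c_2$, hence $\sigma=c_1+O(e^{-\chi n})$. Since $m_k\in\mathcal R$, it follows that $|\delta|$ is smaller than $c_1$ by a definite amount.

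Call $k$ \emph{exceptional} if $|\delta_k|\ge c_2+\ve c_1/2$. Suppose that $k$ is exceptional and $\delta_k>0$. Then $P(\delta_k)<0<P(-\delta_k)$, and both are bounded away from zero. So the right side of \eqref{E} is less than a negative constant, whatever the value of $W$. By \eqref{Rm}, there is a constant $\kappa'>0$ such that
$$\cosh(a_{k-1}/2)\ge e^{(\delta_k+\kappa')/2}\cosh(b_{k-1}/2).$$
As $\log\cosh$ is increasing and $1$-Lipschitz on $(0,\infty)$, we obtain $\delta_{k-1}\ge\delta_k+\kappa'$. If $\delta_k<0$ the signs are reversed, and $\delta_{k-1}\le\delta_k-\kappa'$. In both cases $k-1$ is exceptional. This can be repeated only a bounded number of times, so no large $k$ is exceptional.

By \eqref{E}, the quantity $p_+P(\delta)e^W-p_-P(-\delta)e^{-W}$ is bounded. There are three cases.
\begin{itemize}
\item If $W\ge\sqrt n$, then $P(\delta)=O(e^{-\sqrt n})$, so $\delta=c_2+O(e^{-\sqrt n})$. Also $\delta>r\sigma$ by \eqref{UW}. By admissibility $r<r_*$. Thus $+\in S_k$ and $m_k\in Q_k^+$.
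\item If $W\le-\sqrt n$, the same argument gives $-\in S_k$ and $m_k\in Q_k^-$.
\item If $|W|<\sqrt n$, then $\delta=rc_1+O(n^{-1/2})$. Since $k$ is not exceptional, admissibility gives $|r|<r_*$. Thus $0\in S_k$ and $m_k\in Q_k^0$.\qedhere
\end{itemize}
\end{proof}

\subsection{Realization of the sequences of symbols}

\begin{pro}\label{real}
Let $s\in\prod_{k\ge0}S_k$ and put $m_{-1}=m_*$. There are $m_k\in Q_k^{s_k}$ for $k\ge0$, and $\theta_k\in\Theta_0$ for $k\ge-1$, such that
\begin{equation}\label{chain}
\M(m_k,T_k)=f_{m_{k-1},\theta_{k-1}}\qquad(k\ge0),
\end{equation}
in the coordinate of Lemma \ref{backward}. They are unique and depend continuously on $s$, and $f_{m_*,\theta_{-1}}\in\T(\omega)$. The same existence, uniqueness and continuity hold for two-sided itineraries and two-sided sequences $s$.
\end{pro}

\begin{proof}
\emph{Hopf circles.} Let $m$ lie in a box and let $T\in(N,M)+\Theta$, with $\tau_m(T)>2$. We claim that $C(m,T)$ is a Hopf circle.

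Regard the break sizes as parameters $c_1',c_2'$. For $c_2'=c_2$ and $0\le c_1'\le c_1$, the derivative $\partial P(\sigma)/\partial c_1'$ is negative and bounded away from zero. By \eqref{tau} and \eqref{UW}, the trace increases as $c_1'$ decreases from $c_1$ to $0$. Next decrease $c_2'$ to $0$, and then move $\delta$ to $0$ with $\sigma$ fixed. During these two moves $P(\sigma)$ is positive and bounded away from zero, so the trace is very large. At the end $h_1=h_2=\mathrm{id}$, and the circle is a Hopf circle. This proves the claim.

\emph{Existence.} Consider the compact convex set of sequences $(m_k,\theta_k)_{k\ge0}$ with $m_k\in Q_k^{s_k}$ and $\theta_k\in\overline{\Theta_0}$. Given such a sequence, put
$$\hat m_k=\Phi_k^{s_k}(\bt(m_{k-1}),\theta_k).$$
The circles $C(\hat m_k,T_k)$ and $C(\hat m_k,T_k+(-1,1))$ have traces $\bt(m_{k-1})$. By the claim, they are Hopf circles with multipliers $a_{k-1}$ and $b_{k-1}$. Lemma \ref{backward} gives $\hat\theta_{k-1}\in\Theta_0$ such that $\M(\hat m_k,T_k)=f_{m_{k-1},\hat\theta_{k-1}}$. The map $(m,\theta)\mapsto(\hat m,\hat\theta)$ is continuous in the product topology. By the Schauder--Tychonoff theorem it has a fixed point, which satisfies \eqref{chain}.

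\emph{Uniqueness and continuity.} By the proof of Lemma \ref{backward} and by Lemma \ref{forward}, a solution of \eqref{chain} satisfies \eqref{Rm} and \eqref{Rp} with no error. Suppose that two sequences of symbols agree up to level $K$. Iterating \eqref{contr} gives $d_k\le C\,5^{-(K-k)}$ for $k\le K$, and a similar bound for $\theta_k$ when $0\le k<K$. The parameter $\theta_{-1}$ depends continuously on $(m_0,\theta_0)$. The two-sided case is identical.

\emph{Combinatorics.} Let $\rho_k'$ be the rotation number of $\M(m_k,T_k)$. By Lemma \ref{forward}, $\rho'_{k+1}=n_k-1/\rho'_k$. Hence $\rho'_k=\rho_k$, which is irrational. Let $\beta_k'$ be the invariant measure of the arc from $x_1$ to $x_2$. This arc consists of $N_k$ fundamental domains and a copy of the interval $0\le t\le(\theta_k)_1$. For the next map, that interval goes from the image of $x_1'$ to $x_2'$. Therefore $\beta_k'=\rho_k(N_k+\beta'_{k+1}-\rho_{k+1})$. Comparing with \eqref{comb2} gives $\beta_k'=\beta_k$.
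\end{proof}

We define $\theta(s)=\theta_{-1}$. This parameter determines all the models \eqref{chain}, hence all the $m_k$, hence $s$. So $s\mapsto\theta(s)$ is injective.

\section{Renormalization for maps with two breaks}\label{s4}

Let $f\in\T(\omega)$ with $\omega$ admissible. From now on $\la<1$ may increase from line to line. The terms $O(\la^k)$ and $o(1)$ may depend on $f$ and on $\sup n_k$. A constant is \emph{universal} if it depends only on $c_1,c_2,\ve$.

We have $F_k=f^{q_k}-p_k$ for some integers $q_k,p_k$. In a coordinate which linearizes $f$, the map $F_k$ is the translation by $\eta_k=\rho_0\cdots\rho_k$; we put $\eta_{-1}=1$. The denominators of the convergents of $\rho_0$ are
$$q_0,\quad q_1-q_0,\quad q_1,\quad q_2-q_1,\quad q_2,\ \dots$$
By the three distance theorem, the points $j\rho_0$, $0\le j<q_k$, cut the circle into arcs of lengths $\eta_{k-1}-\eta_k$ and $\eta_{k-1}$.

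\begin{lemma}\label{window}
The map $F_k$ is smooth on $I_k^A$ and on $I_k^B$. It has breaks of size $c_1$ at the ends of $J_k$ and a break of size $c_2$ at $z_k$. The map $F_{k-1}$ is smooth near $J_k$, and $\mu(I_k^A)=\beta_k\eta_{k-1}$. Moreover $J_{k+1}\subset\operatorname{int}I_k^A$. If $A,B,G$ denote the three branches of level $k$, then
\begin{equation}\label{words}
F_{k+1}|I_{k+1}^A=AG^{-1}B^{M_k-1}A^{N_k},\qquad F_{k+1}|I_{k+1}^B=AG^{-1}B^{M_k}A^{N_k-1}.
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction. Use the linearizing coordinate with $y_k=0$ and unit $\eta_k$, and let primes denote level $k+1$. By \eqref{comb} and \eqref{comb2},
$$z_k=N_k+\beta'-\rho',\qquad Gy_k=n_k-\rho',\qquad y_{k+1}=1-\rho',\qquad z_{k+1}=1-\rho'+\beta'.$$
In particular $J_{k+1}=[1-\rho',2-\rho']$.

Let $x\in I^A_{k+1}$. The first $N_k$ points of its $F_k$-orbit lie in $I_k^A$, and the next $M_k-1$ lie in $I_k^B$. For $x\in I^B_{k+1}$ these numbers are $N_k-1$ and $M_k$. In both cases the following point lies in $G([y_k,F_ky_k])$, where $F_k=GAG^{-1}$. This gives \eqref{words}.

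The orbit of $y_{k+1}$ meets only the break $Gy_k$, and that of $z_{k+1}$ meets only the break $z_k$. This gives the sizes at these two points. The size at $F_ky_{k+1}$ follows by commutation with $F_k$.
\end{proof}

\subsection{Bounded geometry for maps in $\T(\omega)$}

Let $V$ be the variation of $\log Df$. We use two facts from \cite[Chapters VI and VII]{H}. The first is Denjoy's inequality $|\log Df^q|\le V$, valid for every denominator $q$ of a convergent. The second is that Lebesgue measure is ergodic for $f$.

Put $w_k(x)=F_k(x)-x$. We have $[x,F_k^2x]\subset[x,F_{k-1}x]\subset[x,F_k^{n_k}x]$. So Denjoy's inequality gives
\begin{equation}\label{geom}
C^{-1}\le w_k(x)/w_{k-1}(x)\le\la,
\end{equation}
and it shows that the values of $w_k$ on $[x,F_{k-1}x]$ are comparable to one another. In particular $|I_k^A|$, $|I_k^B|$, $|J_k|$ and $|J_{k+1}|$ are comparable.

Let $I$ be one of the intervals $I_k^A$, $I_k^B$, $F_{k-1}(I_k^A)$. By \eqref{comb2}, $\mu(I)<\eta_{k-1}-\eta_k$. So the intervals $f^j(I)$, $0\le j<q_k$, are disjoint. They have no break in their interiors, because $F_k$ is smooth on $I$ and jumps of the same sign cannot cancel. Their lengths are $O(\la^k)$. Their total length $\ell(I)$ is bounded below, since each of them has length comparable to the corresponding interval in the cover $f^j(J_k)$, $0\le j<q_k$, of the circle.

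We now quote \cite[Proposition 2.3]{CS1}. Suppose that the intervals $f^j(I)$, $0\le j<i$, have bounded total length and no break in their interiors. Normalize $f^i|I$ affinely to a diffeomorphism of $[0,1]$. Then it is within $C\max_j|f^j(I)|^\nu$, in the $C^2$ norm, of the Moebius diffeomorphism of $[0,1]$ with the same total nonlinearity.

Let $A_k$ and $B_k$ be the Moebius maps obtained in this way from $F_k|I_k^A$ and $F_k|I_k^B$, and put $G_k=A_{k-1}$. In the coordinate where $J_k=[0,1]$, they are $O(\la^k)$-close in $C^2$ to the three branches of $R^kf$. We represent them by the matrices of $SL(2,\R)$ whose denominators are positive on the relevant intervals. For such a matrix $A$,
\begin{equation}\label{trloc}
\tr A=2\cosh\big(\tfrac12\log DA(x)\big)+(A(x)-x)\,D\big[(DA)^{-1/2}\big],
\end{equation}
where the last derivative is a constant.

The following lemma is a qualitative form of \cite[Theorem 2]{CS1}.

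\begin{lemma}\label{concave}
For $I$ as above, $\int_I D^2F_k/DF_k=-c\,\ell(I)+o(1)$.
\end{lemma}

\begin{proof}
The left side equals $\int u_k\,D^2f/Df$, where $u_k$ is the indicator function of $\bigcup_{j<q_k}f^j(I)$. We have $\|u_k\circ f-u_k\|_{L^1}\to0$. So every weak-$*$ limit of the $u_k$ is invariant, hence constant by ergodicity. Since $\int D^2f/Df=-c$, the lemma follows.
\end{proof}

Thus for large $k$ the maps $A_k$ and $B_k$ are concave, with nonlinearity bounded away from zero. They also move the points of their intervals to the right by a definite amount. Hence they are hyperbolic, and each interval lies between the two fixed points. After rescaling, they stay in a compact family of such maps. Define $m_k=(a_k,b_k)$ by
$$(\tr A_k,\tr B_k)=\bt(m_k).$$
By concavity,
\begin{equation}\label{slopes}
|\log DA_k|<a_k\ \text{ on }I_k^A,\qquad |\log DB_k|<b_k\ \text{ on }I_k^B.
\end{equation}

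Let $X_A$ and $X_B$ be the Moebius charts which conjugate $A_k$ and $B_k$ to $D_{a_k}$ and $D_{b_k}$, normalized by $X_A(y_k)=X_B(z_k)=1$. We choose the signs of their matrices so that they send $(x,1)$ to a positive multiple of some $v(\zeta)$ on the relevant interval. Define $T_k=(T_1,T_2)$ by
$$X_A(z_k)=e^{a_kT_1},\qquad X_B(F_{k-1}y_k)=e^{b_kT_2},$$
and put $\theta_k=T_k-(N_k,M_k)$. We have $F_k^{N_k}y_k<z_k<F_k^{N_k+1}y_k$ and $F_k^{M_k-1}z_k<F_{k-1}y_k<F_k^{M_k}z_k$. So $\theta_k\in\Theta$ for large $k$.

\begin{pro}\label{pseudo}
The sequence $(m_k,\theta_k)$ satisfies \eqref{Rm} and \eqref{Rp} with errors $O(\la^k)$. In the chart $X_A$, the maps $A_k,B_k,G_k$ and the point $z_k$ are given, up to $O(\la^k)$, by smooth functions of $(m_k,T_k)$ which do not depend on $f$.
\end{pro}

\begin{proof}
Drop the index $k$, and write $\approx$ for equality up to $O(\la^k)$. By continuity of $F_k$ and Lemma \ref{window},
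$$A(z)\approx B(z),\qquad DB(z)\approx e^{c_2}DA(z).$$
The same relations hold at $Gy$ for the pair $B$, $GAG^{-1}$, with $c_1$ in place of $c_2$. These conditions characterize $H_2$ and $H_1$, so
$$X_BX_A^{-1}D_a^{T_1}\approx H_2,\qquad X_AG^{-1}X_B^{-1}D_b^{T_2}\approx H_1.$$
This proves the second assertion. By Proposition \ref{trace} it also gives, for bounded integers $i$ and $j$,
\begin{equation}\label{tij}
\tr(G^{-1}B^jA^i)\approx\tau_m(T_1-i,T_2-j).
\end{equation}

The relations \eqref{words} hold for the matrices up to $O(\la^k)$. Taking their traces and using \eqref{tij}, with $(i,j)=(N+1,M-1)$ and $(i,j)=(N,M)$, we get \eqref{Rp}. They also give
$$G_{k+1}^{-1}B_{k+1}^{-1}A_{k+1}\approx A_k^{-N_k}B_k^{-1}A_k^{N_k}.$$
Shifting the index, $\tr(G_k^{-1}B_k^{-1}A_k)\approx\tr B_{k-1}$. Moreover $\tr G_k^{-1}=\tr A_{k-1}$. So \eqref{tij} with $(i,j)=(0,0)$ and $(i,j)=(1,-1)$ gives \eqref{Rm}.
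\end{proof}

\subsection{Universal bounds}

To apply Section \ref{s3} we need a set $\mathcal R$ which depends neither on $f$ nor on the itinerary.

\begin{pro}\label{universal}
We have $\liminf\sigma_k\ge c_1$. There is a universal compact set $\mathcal R\subset(0,\infty)^2$ such that, if $L$ exceeds a universal constant, then $m_k\in\mathcal R$ for all large $k$.
\end{pro}

\begin{proof}
Consider the break $F_{k-1}y_k$. To its left, $\log DF_k>-b_k-o(1)$ by \eqref{slopes}. To its right, $F_k$ is close to a Moebius map which is concave by Lemma \ref{concave} and has trace $\tr A_k+o(1)$. So $\log DF_k<a_k+o(1)$ there. Hence $c_1<\sigma_k+o(1)$.

\emph{Upper bound.} Let $\Lambda_k=\sup_{J_k}|\log DF_k|$. By Lemma \ref{concave}, the variation of $\log DF_k$ inside $J_k$ is at most $3c$ for large $k$. Since $F_k$ and $F_{k-1}$ commute,
\begin{equation}\label{period}
\big|\log w_k(F_{k-1}y_k)-\log w_k(y_k)\big|\le\Lambda_{k-1}.
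\end{equation}
Suppose that $\log DF_k\ge\Lambda>0$ on $J_k$. Then $w_k$ increases on $J_k$, and it is multiplied by at least $e^\Lambda$ at each of $n_k-1$ iterates of $y_k$. So \eqref{period} gives $\Lambda\le\Lambda_{k-1}/(n_k-1)$. The same holds if $\log DF_k\le-\Lambda$. Therefore $\Lambda_k\le3c+\Lambda_{k-1}/2$, and $\Lambda_k\le7c$ for large $k$.

Apply \eqref{trloc} at the left ends of $I_k^A$ and $I_k^B$. At these points $w_k$ is smaller than the length of the interval. So both traces are at most $3e^{\Lambda_k/2}+o(1)$. Thus $a_k,b_k\le7c+4$.

\emph{Lower bound.} In the rest of the proof the constants are universal. Let $A$ be a concave Moebius map with fixed points $x_-<x_+$ and trace $2\cosh(a/2)$, where $a\le7c+4$. In the coordinate $e^\zeta=(x-x_-)/(x_+-x)$,
$$A(x)-x=\frac{(x_+-x_-)(e^a-1)e^\zeta}{(1+e^\zeta)(1+e^{\zeta+a})},\qquad DA(x)=e^a\Big(\frac{1+e^\zeta}{1+e^{\zeta+a}}\Big)^2.$$
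So $\log(A(x)-x)$ is $1$-Lipschitz in $\zeta$, and up to an additive constant it equals $-|\zeta|+O(1)$. Moreover $\log DA\to\mp a$ as $\zeta\to\pm\infty$, uniformly in $a$.

Put $d=(c_1-c_2)/3$ and suppose that $b_k\le d$. Then $a_k\ge c_1-d-o(1)$, and
$$\log DA_k(z_k)\ge-b_k-c_2-o(1)\ge-a_k+d/2.$$
So the coordinate $\zeta$ of $z_k$ for $A_k$ is at most $C$. That of $y_k$ is smaller by $a_kT_1$. It follows that $\log w_k$ increases by at least $a_kT_1-C$ across $I_k^A$. Across $I_k^B$ it decreases by at most $b_kT_2+o(1)$. By \eqref{period},
$$b_kT_2\ge a_kT_1-C.$$
Since $N_k,M_k\ge\ve n_k/2$, this bounds $b_k$ from below when $L$ is large.

If $a_k\le d$, then $\log DB_k(z_k)\le b_k-d/2$. So the coordinate of $z_k$ for $B_k$ is at least $-C$, and $\log w_k$ decreases by at least $b_kT_2-C$ across $I_k^B$. As before we get $a_kT_1\ge b_kT_2-C$, which bounds $a_k$ from below.
\end{proof}

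Enlarge $\mathcal R$ so that it contains $m_*$ and the boxes, and fix $L$ as required in Section \ref{s3}. By Proposition \ref{coding}(A), for every large $k$ there is a unique $s_k(f)\in S_k$ such that $m_k\in Q_k^{s_k(f)}$. We choose the finitely many remaining symbols arbitrarily.

\begin{pro}\label{conv}
If $f,g\in\T(\omega)$ and $s_k(f)=s_k(g)$ for all large $k$, then $d_{C^2}(R^kf,R^kg)=O(\la^k)$.
\end{pro}

\begin{proof}
Tildes refer to $g$. We may assume $\la\ge1/2$. By Proposition \ref{pseudo} and \eqref{contr}, there is $k_0$ such that
$$d_k\le\tfrac1{10}(d_{k-1}+d_{k+1})+C\la^k\qquad(k>k_0).$$
For $C'$ large, the bounded sequence $u_k=d_k-C'\la^k$ satisfies $u_{k_0}\le0$ and $u_k\le\frac1{10}(u_{k-1}+u_{k+1})$. Hence $\sup u_k\le0$. So $d_k=O(\la^k)$, and by \eqref{contr} also $T_k-\tilde T_k=O(\la^k)$.

Let $K_k$ be the Moebius map which sends $(y_k,z_k,F_{k-1}y_k)$ to the corresponding triple for $g$. It maps $J_k$ onto $\tilde J_k$ with bounded distortion. By Proposition \ref{pseudo}, after rescaling it conjugates $A_k,B_k,G_k$ to $\tilde A_k,\tilde B_k,\tilde G_k$ up to $O(\la^k)$.

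The triple of level $k+1$ is obtained from that of level $k$ by words of bounded length in the three branches and their inverses. Hence $K_{k+1}$ and $K_k$ are $O(\la^k)$-close in $C^2$ on $J_{k+1}$, after rescaling.

Let $\nu_k$ be the absolute value of the total nonlinearity of $K_k$ on $J_k$. The nonlinearity of $K_k$ has constant sign and comparable values on $J_k$. Also $J_k\setminus J_{k+1}$ fills a definite proportion of $J_k$. So $\nu_{k+1}\le\la\nu_k+O(\la^k)$, and $\nu_k=O(\la^k)$. Thus $K_k$ is affine up to $O(\la^k)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{real} provides the maps $f_s\in\T(\omega)$. By Lemma \ref{forward}, the renormalizations of $f_s$, read in projective charts, are the models \eqref{chain}. On $J_k$ a projective chart differs from an affine one by $O(|J_k|)$ in $C^2$, after rescaling. So the pair $m_k$ attached to $f_s$ in this section differs by $o(1)$ from the pair in Proposition \ref{real}. Hence $s_k(f_s)=s_k$ for all large $k$.

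For $f\in\T(\omega)$, apply Proposition \ref{conv} to $f$ and $f_{s(f)}$. For uniqueness, note that if $d_{C^2}(R^kf,R^kf_s)\to0$, then the traces of the two maps are asymptotic. The boxes of a given level are a definite distance apart, so the symbols eventually agree.
\end{proof}

\section{Regularity of the conjugacy}\label{s5}

The passage from convergence of renormalizations to smoothness of the conjugacy follows a classical scheme; compare \cite{SK,CS2}. We include the argument, starting with a lemma.

\begin{lemma}\label{stab}
Let $u$ and $v$ be lifts of piecewise smooth circle homeomorphisms with the same irrational rotation number. Assume that its partial quotients are at most $K$, and that $\log Du$ and $\log Dv$ have variation at most $V$. Let $H$ be the conjugacy with $H(0)=0$. Then $\|H-\mathrm{id}\|_{C^0}\le C\|u-v\|_{C^0}^{\gamma}$, where $C,\gamma>0$ depend only on $K$ and $V$.
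\end{lemma}

\begin{proof}
Every $i\ge1$ is a sum of $O(\log(i+1))$ denominators of convergents (Ostrowski's expansion). By Denjoy's inequality, $v^i$ is $Ci^C$-Lipschitz. Telescoping gives
$$|u^i(0)-v^i(0)|\le C\ell^{C+1}\|u-v\|_{C^0}\qquad(i\le\ell).$$
As in \eqref{geom}, the first $\ell$ points of either orbit cut the circle into arcs of length at most $C\ell^{-\gamma'}$, for some $\gamma'>0$. Now $H$ is monotone and $H(u^i(0))=v^i(0)$. It remains to take for $\ell$ a small negative power of $\|u-v\|_{C^0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(i)$\Rightarrow$(ii). Put $\varphi=\log Df-\log Dg\circ h$. The jumps cancel, so $\varphi$ is continuous, and
\begin{equation}\label{mod}
|\varphi(x)-\varphi(x')|\le C\big(|x-x'|+|h(x)-h(x')|\big).
\end{equation}
Let $\varphi_k=\log DF_k-\log D\tilde F_k\circ h$. This is the Birkhoff sum of $\varphi$ of length $q_k$.

Identify the ends of $J_k$, so that $R^kf$ becomes a homeomorphism of $\R/\Z$, and do the same for $g$. These two maps satisfy the hypotheses of Lemma \ref{stab} uniformly in $k$. By Proposition \ref{conv} they are $O(\la^k)$-close. So $h|J_k$, after rescaling, is $O(\la^k)$-close to the identity. It sends $I_k^A$ and $I_k^B$ onto the corresponding intervals for $g$. Using Proposition \ref{conv} again,
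\begin{equation}\label{onJ}
\varphi_k=O(\la^k)\quad\text{on }J_k.
\end{equation}

We extend this bound to the whole circle. Let $l<k$. Then $F_k=F_l^{\,p}F_{l-1}^{-p'}$ with $0\le p,p'\le C^{k-l}$. Starting from $x'\in J_l$, apply $F_l$ a total of $p$ times, and apply $F_{l-1}^{-1}$ whenever the point leaves $J_l$. At most one further application of $F_{l-1}$ leads to $F_kx'$. So $\varphi_k(x')$ is a signed sum of at most $2p+1$ values of $\varphi_l$ and $\varphi_{l-1}$ on $J_l$. By \eqref{onJ}, $\varphi_k(x')=O(C^{k-l}\la^l)$.

Every point of the circle has the form $x=f^i(x')$, with $x'\in J_l$ and $0\le i<q_l$. By \eqref{mod} and \eqref{geom},
$$|\varphi_k(x)-\varphi_k(x')|\le\sum_{j<i}\big|\varphi(F_kf^jx')-\varphi(f^jx')\big|
\le C\la^{k-l}\sum_{j<q_l}\big(w_l(f^jx')+\tilde w_l(hf^jx')\big).$$
The last sum is at most $2$, because the corresponding intervals are disjoint. Take for $k-l$ a small fixed fraction of $k$. Then $\|\varphi_k\|_{C^0}=O(\la^k)$.

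The denominators of the convergents are the numbers $q_k$ and $q_k-q_{k-1}$. So by Ostrowski's expansion all Birkhoff sums of $\varphi$ are uniformly bounded. By the Gottschalk--Hedlund theorem, $\varphi=\psi\circ f-\psi$ with $\psi$ continuous. Hence $\psi\circ F_k-\psi=O(\la^k)$.

Every point of $[x,F_{k-1}x]$ is a limit of points $F_j^{i_j}\cdots F_k^{i_k}(x)$ with bounded exponents. So the oscillation of $\psi$ on this interval is $O(\la^k)$. Its length is at least $C^{-k}$, by \eqref{geom}. Therefore $\psi$ is H\"older continuous.

The measures $\mu_1=dh$ and $\mu_2=e^{-\psi}dx$ both have Jacobian $Dg\circ h$ under $f$. The intervals $f^j(J_k)$, $0\le j<q_k$, cover the circle with multiplicity at most two. By bounded distortion, the ratios $\mu_1(f^jJ_k)/\mu_2(f^jJ_k)$ are comparable to one another, hence to $1$. Letting $k\to\infty$, we see that $\mu_1$ has a bounded density with respect to $\mu_2$. This density is invariant, so it is constant by ergodicity. Thus $Dh$ is a constant multiple of $e^{-\psi}$, which proves (ii).

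(ii)$\Rightarrow$(iii) is clear.

(iii)$\Rightarrow$(i). Let $h$ have a finite non-zero derivative at $x$. Choose $i<q_k$ with $x\in f^i(J_k)$. The map $f^i$ is smooth on $I_k^A$ and, after rescaling, $O(\la^k)$-close to a Moebius map there. Consider the interval $E=f^i([y_k,F_ky_k])$. On it $F_k=f^iF_kf^{-i}$ is $O(\la^k)$-close to a Moebius map with trace $2\cosh(a_k/2)$. The same holds for $g$ on $h(E)$, with $\tilde a_k$ in place of $a_k$.

Both $E$ and $F_k(E)$ lie in $f^i(J_k)$, and their lengths are comparable to $|f^i(J_k)|$. By differentiability at $x$, the restriction of $h$ to $f^i(J_k)$ tends uniformly to the identity after rescaling. So the two Moebius maps are $o(1)$-close on an interval of definite length, and $a_k-\tilde a_k\to0$. In the same way $b_k-\tilde b_k\to0$. Hence the symbols agree for large $k$.

A monotone function is differentiable almost everywhere. So if (iii) fails, then $Dh=0$ almost everywhere. The last assertion of the theorem follows by taking $g=f_{s(f)}$.
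\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) The set $S_k$ has one element for all large $k$, so Theorem \ref{T2} applies to every pair of maps.

(b) Infinitely many of the sets $S_k$ have three elements. So $\prod S_k$ is a Cantor set, and so is its image under $s\mapsto\theta(s)$. Give $\prod S_k$ the product of the uniform measures. By Theorem \ref{T2}, $\Psi(\theta(s))$ depends only on the tail of $s$. By Kolmogorov's zero-one law it is constant on a set of full measure. Each tail class is countable, hence has measure zero. So this set meets uncountably many tail classes. By Theorem \ref{T2}, the conjugacy between maps with different tails is singular.

(c) Extend $\omega$ to a constant two-sided itinerary. To $s\in\{-,0,+\}^{\Z}$ associate the model $\M(m_0,T_0)=f_{m_{-1},\theta_{-1}}$ given by Proposition \ref{real}. It belongs to $\T(\omega)$ and depends continuously on $s$. By Lemma \ref{forward} and uniqueness, its renormalization is the model associated with the shifted sequence.

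This model determines all the later ones by Lemma \ref{forward}, and all the earlier ones by Lemma \ref{backward}. So it determines $s$. The correspondence is therefore a homeomorphism onto its image, and it conjugates the shift to renormalization.
\end{proof}

\end{document}
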